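\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\renewcommand{\geq}{\geqslant}\renewcommand{\leq}{\leqslant}
\newcommand{\PP}{\mathbb P}\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}\newcommand{\cF}{\mathcal F}
\newcommand{\sE}{\mathsf E}\newcommand{\sJ}{\mathsf J}
\newcommand{\sM}{\mathsf M}\newcommand{\sH}{\mathsf H}
\newcommand{\hX}{\widehat X}\newcommand{\hR}{\widehat R}
\newcommand{\ve}{\varepsilon}\newcommand{\vp}{\varphi}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Kbar}{\overline{\mathrm K}}
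\newcommand{\Xdiv}{X^{\mathrm{div}}}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\DF}{DF}

\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{propintro}[theointro]{Proposition}
\newtheorem{conj}[theointro]{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem*{remarks*}{Remarks}

\title[Constant scalar curvature and stability of blow-ups]
{Constant scalar curvature K\"ahler metrics and the stability of point blow-ups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that a polarized manifold with finite automorphism group carries a
K\"ahler metric of constant scalar curvature if and only if its small one-point
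blow-ups are K-stable in the ordinary sense. This condition is the
$\Kbar$-stability which Donaldson proposed in 2010 as a substitute for
K-stability. The analogous statement is proved for extremal metrics, with no
restriction on the automorphism group. The method is to estimate the effect of
the blow-up on all test
configurations at once.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $n\geq2$ and let $L$ be an
ample line bundle. The Yau--Tian--Donaldson conjecture \cite{D1} predicted that
$c_1(L)$ contains a constant scalar curvature K\"ahler (cscK) metric exactly
when $(X,L)$ is K-polystable. Three recent results have changed the status of
this prediction:
\begin{itemize}
\item Boucksom and Jonsson \cite{BJ2}, and Darvas and Zhang \cite{DZ}, building
on work of Chen--Cheng \cite{CC} and C.~Li \cite{Li1}, have characterized
existence by stronger conditions, in which either the class of degenerations or
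the numerical invariant is modified;

\item Trusiani \cite{T1} has shown that existence is equivalent to
\emph{uniform} K-stability modulo automorphisms;

\item J.~Liu \cite{Liu} has found a K-polystable fivefold with no extremal
metric, so that the original conjecture is false.
\end{itemize}
One would still like to know whether existence can be read off from the
\emph{signs} of the Donaldson--Futaki invariants of ordinary test
configurations.

Donaldson suggested an answer in 2010, when the examples of \cite{ACGT} had
already cast doubt on the conjecture. For $x\in X$, let $\hX_x$ be the blow-up
of $X$ at $x$, let $E$ be the exceptional divisor, and put $L_\ve=L-\ve E$. The
parameter $\ve$ will always be positive and rational. Following \cite{D3}, we
call $(X,L)$ \emph{$\Kbar$-stable} if there is $\ve_0>0$ such that
$(\hX_x,L_\ve)$ is K-stable for all $x\in X$ and all $\ve<\ve_0$. A cscK manifold
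with finite automorphism group has this property, because its blow-ups carry cscK
metrics by gluing. Our first result is the converse.

\begin{theointro}\label{thA}
The following conditions are equivalent.
\begin{enumerate}
\item The group $\Aut(X,L)$ is finite and $c_1(L)$ contains a cscK metric.
\item $(X,L)$ is $\Kbar$-stable.
\item For every $x\in X$, there are arbitrarily small $\ve$ such that
$(\hX_x,L_\ve)$ is K-semistable.
\end{enumerate}
\end{theointro}

Here $\Aut(X,L)$ is the group of automorphisms of $X$ which preserve $L$. When it
is infinite, only the fixed points of a maximal torus should be blown up:

\begin{theointro}\label{thB}
Let $T$ be a maximal torus of $\Aut(X,L)$. The following conditions are
equivalent.
\begin{enumerate}
\item The class $c_1(L)$ contains an extremal K\"ahler metric.
\item For every $x\in X^T$ and all sufficiently small $\ve$, the class
$c_1(L_\ve)$ on $\hX_x$ contains an extremal K\"ahler metric.
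\item For every $x\in X^T$, there are arbitrarily small $\ve$ such that
$(\hX_x,L_\ve)$ is K-semistable relative to $T$.
\end{enumerate}
\end{theointro}

An extremal metric is cscK exactly when the Futaki character vanishes, so this
also covers cscK metrics with arbitrary automorphism group. The implication
$(1)\Rightarrow(2)$ is the gluing theorem of Arezzo--Pacard--Singer and
Sz\'ekelyhidi \cite{AP,APS,Sz2}, and Theorem~\ref{thB} contains its converse.

The closest earlier work is Stoppa's proof that cscK manifolds are K-stable. Its
algebraic half may be stated as follows.

\begin{propintro}[\cite{St1}]\label{prC}
If $(\hX_x,L_\ve)$ is K-semistable for all $x$ and all small $\ve$, then $(X,L)$
is K-stable.
\end{propintro}

The argument was extended to extremal metrics in \cite{SS} and to K\"ahler
classes in \cite{DR}. Donaldson \cite{D4} pushed it towards b-stability, and
Sz\'ekelyhidi \cite{Sz3}, with an appendix by Boucksom, applied it to
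filtrations. None of these papers reaches a condition which is known to give
existence. The difficulty is that Stoppa's expansion in $\ve$ is valid in a
range which depends on the test configuration. We remove this dependence, and
obtain in particular an effective form of Proposition~\ref{prC}:

\begin{theointro}\label{thD}
There is a constant $C$, depending only on $(X,L)$, with the following property.
Suppose that for a single $\ve<1/C$, the pair $(\hX_x,L_\ve)$ is K-semistable for
every $x\in X$. Then every test configuration of $(X,L)$ satisfies
$$
\DF(\cX,\cL)\geq\frac{n(n-1)}{L^n}\,(1-C\ve)\,\ve^{n-1}\,\|(\cX,\cL)\|,
$$
where $\|\cdot\|$ is the minimum norm. Thus $(X,L)$ is uniformly K-stable.
\end{theointro}

\begin{remarks*}
(i) The proof of Theorem~\ref{thD} is purely algebraic. To pass from stability
to metrics in Theorems~\ref{thA} and~\ref{thB} we use the preprints \cite{BJ2,T1},
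in the form recorded in Theorem~\ref{thquoted}. In the other direction,
Theorem~\ref{thD} together with \cite{AP,D2} recovers, without pluripotential
theory, the uniform K-stability of cscK manifolds with finite automorphism group
\cite{BDL,BHJ2}.

(ii) One cannot test at a single point chosen in advance, since blowing up may
turn a strictly semistable manifold into a stable one; see \cite{DS}.

(iii) Theorem~\ref{thB} shows that ordinary test configurations do detect the
absence of an extremal metric on Liu's fivefold, once a suitable fixed point has
been blown up.
\end{remarks*}

In view of \cite{DR,T2} we expect projectivity to be unnecessary.

\begin{conj}
Theorem~\ref{thA} holds for any K\"ahler class on a compact K\"ahler manifold,
with the reduced automorphism group in place of $\Aut(X,L)$ and with K-stability
understood as in \cite{DR}.
\end{conj}

We do not prove this: our arguments count sections of line bundles.

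\subsection*{Outline}

Our argument has a parallel in an idea of Rollin and Singer \cite{RS}, which has its
origin in \cite{LS}. They describe a blow-up of a ruled surface by a
\emph{parabolic structure}, made of points $Q_j$ with weights $\alpha_j$. A
section $\Sigma$ then has the slope
\begin{equation}\label{eRS}
\mu(\Sigma)=\Sigma^2+\sum_{Q_j\notin\Sigma}\alpha_j-\sum_{Q_j\in\Sigma}\alpha_j,
\end{equation}
and they obtain metrics by gluing when all slopes are positive. Formula
\eqref{eRS} can also be read backwards. If $\mu(\Sigma)\geq0$ wherever we put one
point of weight $\alpha$, then $\Sigma^2\geq\alpha$, because the point may be put
on $\Sigma$. So semistability of all parabolic structures of a given weight forces
stability of the underlying object, with a margin independent of $\Sigma$.

In \S2 we define a parabolic slope for test configurations in any dimension. Our
main theorem, Theorem~\ref{thmain}, says that it bounds from above the
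Donaldson--Futaki invariants of certain degenerations of $\hX_x$, with an error
which is uniform in the test configuration. Theorems~\ref{thA}, \ref{thB}
and~\ref{thD} are deduced in the same section.

For fixed $\ve$, the divisor induced by a test configuration on a degeneration of
$\hX_x$ is big, but usually not nef. In \S3 we study the curve class which
measures the resulting loss of intersection numbers. In \S4 we show that the
error terms are absorbed by a loss of entropy. The return from big divisors to
test configurations is carried out in \S5.

\section{Parabolic slopes of test configurations}

We fix a torus $T\subset\Aut(X,L)$, which may be trivial and need not be maximal,
and a lift of its action to $L$. Put
$$
V=L^n,\qquad S=-nV^{-1}K_X\cdot L^{n-1},\qquad R_m=H^0(X,mL).
$$
The letter $C$ denotes constants depending only on $(X,L,T)$, and $m$ is always
large and divisible. Pull-backs of divisors are omitted from the notation. We
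also fix $\ve_1\in\QQ_{>0}$ such that $L_\ve$ is ample for all $x$ and all
$\ve\leq\ve_1$; if $kL$ is very ample, $\ve_1=1/2k$ will do.

\subsection{Test configurations}\label{sstc}

The facts in this subsection are standard. We refer to \cite{BHJ}, and to
\cite{Sz1} for relative stability.

Let $\Xdiv$ consist of the trivial valuation of $\CC(X)$ and of the positive
rational multiples of the valuations $\ord_P$, where $P$ is a prime divisor over
$X$. Each $v\in\Xdiv$ has a log discrepancy $A(v)\geq0$ and a closed centre
$c(v)\subset X$. For the trivial valuation these are $0$ and $X$. The log
canonical threshold of a divisor at a point is at least the inverse of its
multiplicity \cite[9.5.13]{Laz}, so
\begin{equation}\label{eizumi}
v(\sigma)\leq A(v)\ord_y\sigma\qquad\text{for }0\neq\sigma\in R_m,\ y\in c(v).
\end{equation}

A \emph{model} of $X$ is a projective manifold $\cX$ with a
$T\times\CC^*$-equivariant birational morphism to $X\times\PP^1$, which is an
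isomorphism away from the fibre $\cX_0=\sum b_FF$ over $z=0$. We require $\cX_0$
to have simple normal crossing support. The restriction $v_F$ of
$b_F^{-1}\ord_F$ to $\CC(X)$ belongs to $\Xdiv$, and
\begin{equation}\label{eK}
\cK_\cX:=K_{\cX/\PP^1}+\cX_{0,\mathrm{red}}-\cX_0=K_X+\sum b_FA(v_F)F.
\end{equation}

A \emph{test configuration} is a model together with a $\QQ$-divisor $\cL=L+G$,
semiample over $\PP^1$, where $G$ is supported on $\cX_0$. Up to pull-back, these
are the $T$-equivariant normal ample test configurations of the usual theory. We
identify $(\cX,\cL)$ with its \emph{potential} $\vp:\Xdiv\to\QQ$. By definition
$\vp(v)$ is the value on $G$ of the $\CC^*$-invariant extension of $v$ which
takes the value $1$ on $z$. Thus $G=\sum b_F\vp(v_F)F$. The supremum of $\vp$ is
attained at the trivial valuation.

The associated filtration is
\begin{equation}\label{efil}
\cF^kR_m=\{\sigma\in R_m:\ v(\sigma)+m\vp(v)\geq k\text{ for all }v\in\Xdiv\}.
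\end{equation}
Equivalently, $\sigma\in\cF^kR_m$ if $z^{-k}\sigma$ extends across $\cX_0$ as a
section of $m\cL$. The numbers $c_F=V^{-1}b_FF\cdot\cL^n$ are non-negative with
sum $1$, and we set
\begin{gather*}
\sE(\vp)=\frac{\cL^{n+1}}{(n+1)V},\qquad \sJ(\vp)=\sup\vp-\sE(\vp),\qquad
\|\vp\|=\sE(\vp)-\sum c_F\vp(v_F),\\
\sH(\vp)=\sum c_FA(v_F),\qquad \sM(\vp)=V^{-1}\cK_\cX\cdot\cL^n+S\,\sE(\vp).
\end{gather*}
All of these except $\sE$ are unchanged when a constant is added to $\vp$. By
\cite[\S7]{BHJ},
\begin{equation}\label{estandard}
0\leq\sJ(\vp)\leq n\|\vp\|,\qquad \sH(\vp)\leq\sM(\vp)+C\sJ(\vp).
\end{equation}
The invariant $\DF$ is defined like $\sM$, with $K_{\cX/\PP^1}$ in place of
$\cK_\cX$. We have $\DF\geq\sM$, with equality after a suitable base change, and
base change multiplies $\sM$ by its degree. Hence K-semistability means that
$\sM\geq0$, the torus being trivial.

Choose a basis of $R_m$ adapted to $\cF$ and made of $T$-eigenvectors, with
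weights $u_i$ and jumping numbers $k_i$. For an affine function $\ell$ on the
space of real weights of $T$, put
$$
\sE_\ell(\vp)=\lim_{m\to\infty}\frac1{\dim R_m}\sum_i
\ell\Big(\frac{u_i}m\Big)\frac{k_i}m,
$$
so that $\sE_1=\sE$. Let $\fa$ be the space of those $\ell$ which have mean zero
for the limit distribution of the $u_i/m$. The covariance of this distribution is
non-degenerate. So there is a unique $\eta\in\fa$ such that
$$
\sM_T:=\sM+\sE_\eta
$$
vanishes on the product configurations given by the one-parameter subgroups of
$T$. One says that $(X,L)$ is \emph{K-semistable relative to $T$} if
$\sM_T\geq0$. Finally we write $|\vp|_T=\max|\sE_\ell(\vp)|$, where $\ell$ runs
through a fixed basis of $\fa$. If $T$ is trivial, then $\sM_T=\sM$ and
$|\vp|_T=0$.

\subsection{The parabolic slope}

A \emph{parabolic point} is a point $x\in X^T$ together with a weight
$\ve\leq\ve_1$. The torus acts on $(\hX_x,L_\ve)$, and we denote by
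$V_\ve,S_\ve,\eta_\ve$ the corresponding data. Since
$K_{\hX_x}=K_X+(n-1)E$,
\begin{equation}\label{eS}
V_\ve=V-\ve^n,\qquad S_\ve V_\ve=SV-n(n-1)\ve^{n-1}.
\end{equation}

We say that $v\in\Xdiv$ \emph{passes through} $x$ if $x$ lies in the closure of
$T\cdot c(v)$. By Borel's fixed point theorem, every $v$ passes through some
point of $X^T$. Define
$$
w_\ve(\vp,v)=\vp(v)+\ve A(v)-\sE(\vp).
$$
We can now state our main theorem.

\begin{theo}\label{thmain}
There are constants $\Lambda,C\geq1$, depending only on $(X,L,T)$, with the
following property. Let $(x,\ve)$ be a parabolic point with $\ve\leq1/2\Lambda$,
let $v\in\Xdiv$ pass through $x$, and let $\vp$ be any test configuration of
$(X,L)$. Put $\alpha_\ve=n(n-1-\Lambda\ve)\ve^{n-1}$. Then there are test
configurations $\psi_p$ of $(\hX_x,L_\ve)$ such that
\begin{equation}\label{emain}
\limsup_{p\to\infty}V_\ve\,\sM_T(\psi_p)\leq
V\sM_T(\vp)+\alpha_\ve\,w_\ve(\vp,v)+C\ve^n\sJ(\vp)+C|\vp|_T.
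\end{equation}
\end{theo}

\begin{remark*}
We call $V\sM_T(\vp)+\alpha_\ve w_\ve(\vp,v)$ the \emph{parabolic slope}. Suppose
that $X$ is a geometrically ruled surface with fibres of degree $1$, and that
$\vp$ is given by the order of vanishing along a section $\Sigma$ with
$\Sigma^2=0$. Then $w_0=-1/2$ for $v=\ord_\Sigma$ and $w_0=1/2$ for the trivial
valuation, and these are the two signs in \eqref{eRS}. In general $w_0$ plays the
part of the Chow weight in Stoppa's expansion \cite{St2}. The correction
$\ve A(v)$ is what allows the constants to be independent of $\vp$.
\end{remark*}

\subsection{Consequences}

Let us deduce the theorems of the Introduction.

\begin{proof}[Proof of Theorem~\ref{thD}]
Take $T$ trivial and let $\vp$ be a test configuration. By definition
$$
\sum c_F\,w_\ve(\vp,v_F)=\ve\sH(\vp)-\|\vp\|,
$$
so some component $F$ satisfies $w_\ve(\vp,v_F)\leq\ve\sH(\vp)-\|\vp\|$. Put the
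parabolic point on $c(v_F)$. By hypothesis the left-hand side of \eqref{emain} is
non-negative, and therefore
$$
0\leq V\sM(\vp)+\alpha_\ve\big(\ve\sH(\vp)-\|\vp\|\big)+C\ve^n\sJ(\vp).
$$
With \eqref{estandard} this gives
$(V+\ve\alpha_\ve)\sM(\vp)\geq(\alpha_\ve-C\ve^n)\|\vp\|$, and the theorem
follows because $\DF\geq\sM$.
\end{proof}

Trusiani's theorem \cite{T1} says that a uniformly K-stable polarized manifold
carries a unique cscK metric. So Theorem~\ref{thD} already gives
$(2)\Rightarrow(1)$ in Theorem~\ref{thA}.

To find one point which destabilizes for all small $\ve$, we use the space
$\mathrm{E}^1_T$ of $T$-invariant non-Archimedean potentials of finite energy
\cite{BJ1,BJ2}. It is the completion of the set of test configurations for a
metric $d_1$, which satisfies $d_1(\vp,\vp')=\sE(\vp)-\sE(\vp')$ whenever
$\vp\geq\vp'$ on $\Xdiv$. The functionals $\sE,\sJ,\sE_\ell$ and the evaluations
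at points of $\Xdiv$ extend continuously to $\mathrm{E}^1_T$, and $\sM$ extends
with values in $\mathbb R\cup\{+\infty\}$. A real cocharacter $\xi$ of $T$ acts
on $\mathrm{E}^1_T$ by \emph{twisting}, which on filtrations is
$k_i\mapsto k_i+\langle\xi,u_i\rangle$. Twisting preserves $\sM_T$, and for
$\ell\in\fa$ it adds to $\sE_\ell$ the covariance of $\ell$ and $\xi$. We quote
two results.

\begin{theo}\label{thquoted}
\begin{enumerate}
\item[(a)] \textup{(Boucksom--Jonsson \cite{BJ2})} Suppose that $T$ is maximal and
that $c_1(L)$ contains no extremal metric. Then there is $\vp\in\mathrm{E}^1_T$,
not a twist of a constant, with $\sM_T(\vp)\leq0$.
\item[(b)] \textup{(Li \cite[\S6]{Li1}, \cite{Li2}; Trusiani \cite{T1})} Every
$\vp\in\mathrm{E}^1_T$ with $\sM(\vp)<\infty$ is a limit of $T$-equivariant test
configurations $\vp_j$ such that $\limsup\sM(\vp_j)\leq\sM(\vp)$.
\end{enumerate}
\end{theo}

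In (b), Li reduces the problem to the approximation of big divisors on models,
and this step is due to Trusiani. A $T$-equivariant proof of it is given in \S5.

\begin{prop}\label{prpoint}
Let $\vp\in\mathrm{E}^1_T$ be non-constant, with $\sM_T(\vp)\leq0$ and
$|\vp|_T=0$. Then there is $x\in X^T$ such that, for all sufficiently small
$\ve$, the pair $(\hX_x,L_\ve)$ is not K-semistable relative to $T$.
\end{prop}

\begin{proof}
If we had $\vp\geq\sE(\vp)$ on $\Xdiv$, the distance from $\vp$ to the constant
$\sE(\vp)$ would be zero. So there is $v\in\Xdiv$ with $\vp(v)<\sE(\vp)$. Choose
$x\in X^T$ through which $v$ passes. For $\ve\leq1/2\Lambda$ we have
$\alpha_\ve\geq\ve^{n-1}$, and hence
$$
\alpha_\ve w_\ve(\vp,v)+C\ve^n\sJ(\vp)<0
$$
for all small $\ve$. Fix such an $\ve$, and apply Theorem~\ref{thmain} to the
$\vp_j$ of Theorem~\ref{thquoted}(b), with the same $x$ and $v$. The constants do
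not depend on $j$, so the right-hand side of \eqref{emain} is negative for large
$j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thB}]
The implication $(1)\Rightarrow(2)$ is the gluing theorem \cite{APS,Sz2}; see
also \cite[Corollary~B]{BJT}. The identity component of $\Aut(\hX_x)$ descends to
$X$, so $T$ is still a maximal torus of $\Aut(\hX_x,L_\ve)$. An extremal manifold
is K-semistable relative to a maximal torus \cite{SS}, whence
$(2)\Rightarrow(3)$.

If (1) fails, take $\vp$ from Theorem~\ref{thquoted}(a) and twist it so that
$|\vp|_T=0$. It is then non-constant, and Proposition~\ref{prpoint} shows that (3)
fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thA}]
The implication $(1)\Rightarrow(2)$ is known \cite{D3}: the blow-ups carry cscK
metrics by \cite{AP}, where the constants can be taken uniform in $x$ since $X$
is compact, and they are then K-stable by \cite{St1}. Clearly
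$(2)\Rightarrow(3)$.

Suppose that (1) fails. We claim that there is a non-constant potential of finite
energy with $\sM(\vp)\leq0$. If $\Aut(X,L)$ contains a copy of $\CC^*$, we take
the product configuration of this action or of its inverse. Otherwise the maximal
torus is trivial. An extremal metric would then be cscK, so $\Aut(X,L)$ would be
reductive by the Matsushima--Lichnerowicz theorem, hence finite, and (1) would
hold. Thus Theorem~\ref{thquoted}(a) applies and proves the claim.
Proposition~\ref{prpoint}, with $T$ trivial, now shows that (3) fails.
\end{proof}

\section{The induced degeneration of the blow-up}

In this section and the next, $x$, $\ve$, $v$ and $\vp$ are as in
Theorem~\ref{thmain}, and $\hX=\hX_x$. The right-hand side of \eqref{emain} does
not change when a constant is added to $\vp$. We may therefore assume that
$G\geq\cX_0$. Then $\cL$ is nef and big. We write $s=\sup\vp$, so that all
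jumping numbers of $R_m$ lie in $[0,ms]$.

\subsection{Generalities}\label{ssvol}

A big class $\cN$ on a projective manifold $\cY$ of dimension $n+1$ has a
positive intersection product $\langle\cN^n\rangle$. This is a curve class, equal
to $\cN^n$ when $\cN$ is nef. We need two theorems of Boucksom, Favre and Jonsson
\cite[Theorems~A and~B]{BFJ}.
\begin{enumerate}
\item[(V1)] The volume is of class $C^1$ on the big cone, with differential
$(n+1)\langle\cN^n\rangle$. In particular
$\langle\cN^n\rangle\cdot\cN=\vol\cN$.
\item[(V2)] If $\cN$ is a big $\QQ$-divisor and $P$ is any prime divisor, then
$$
\langle\cN^n\rangle\cdot P=\limsup_{m\to\infty}\frac{n!}{m^n}\,
\operatorname{rank}\big(H^0(\cY,m\cN)\to H^0(P,m\cN)\big).
$$
\end{enumerate}

\subsection{The defect class}

Choose a model $\cY$ of $\hX$ which dominates $\cX$, and let $\cE\subset\cY$ be
the proper transform of $E\times\PP^1$. From now on $F$ runs through the
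components of $\cY_0$, while $A$ continues to denote log discrepancy \emph{over
$X$}. Computing discrepancies over $X\times\PP^1$ as in \eqref{eK}, we find
\begin{equation}\label{eKY}
\cK_\cY=K_X+(n-1)\cE+\sum b_FA(v_F)F,\qquad \cL=L+\sum b_F\vp(v_F)F.
\end{equation}
For $0\leq t\leq\ve$, put
$$
\cL_t=\cL-t\cE=L_t+G+t(E-\cE).
$$
The divisor $E-\cE$ is effective and supported on $\cY_0$, so $\cL_t$ is big. For
rational $t$, decomposition under $\CC^*$ gives
\begin{equation}\label{esections}
H^0(\cY,m\cL_t)=\bigoplus_{k\geq0}z^{-k}\,
\{\sigma\in\cF^kR_m:\ \ord_x\sigma\geq mt\}.
\end{equation}
We define the \emph{defect class} and its masses by
$$
\gamma=\cL^n-\langle\cL_\ve^n\rangle,\qquad m_F=b_F\,\gamma\cdot F.
$$

\begin{lemma}\label{lgamma}
The class $\gamma$ is non-negative on nef divisors. Moreover $m_F\geq0$ for all
$F$, and $\sum m_F=\ve^n$.
\end{lemma}

\begin{proof}
Let $P\neq\cE$ be a prime divisor. The canonical section of $m\ve\cE$ does not
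vanish identically on $P$. Multiplication by it therefore embeds the restriction
to $P$ of $H^0(\cY,m\cL_\ve)$ into that of $H^0(\cY,m\cL)$, and (V2) gives
$\gamma\cdot P\geq0$. Taking for $P$ a general very ample divisor, or a component
of $\cY_0$, we obtain the first two assertions.

Since $\cL_\ve-L_\ve$ is effective and supported on $\cY_0$, every section of
$mL_\ve$ on the fibre $\cY_1$ extends to $\cY$. So
$\langle\cL_\ve^n\rangle\cdot\cY_1=V_\ve$, and
$\sum m_F=\gamma\cdot\cY_0=\gamma\cdot\cY_1=\ve^n$.
\end{proof}

The intersection with $\cE$ is described by the continuous function
$$
\delta(t)=nt^{n-1}s-\langle\cL_t^n\rangle\cdot\cE.
$$
The position of the parabolic point enters through the next lemma.

\begin{lemma}\label{ldelta}
For $0\leq t\leq\ve$ we have $\delta(t)\geq0$ and
$$
\delta(t)\geq nt^{n-1}\big(s-\vp(v)-tA(v)\big).
$$
\end{lemma}

\begin{proof}
The trivial valuation passes through $x$, so the first inequality is a case of
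the second. By continuity we may take $t$ positive and rational.

Let $\sigma\in R_m$ be a $T$-eigenvector. The set of points $y$ at which
$v(\sigma)\leq A(v)\ord_y\sigma$ is closed and $T$-invariant. It contains $c(v)$
by \eqref{eizumi}, so it contains $x$.

The kernel of the restriction of \eqref{esections} to $\cE$ is obtained by
requiring $\ord_x\sigma>mt$ in each summand. So each summand contributes at most
$\binom{mt+n-1}{n-1}$ to the rank. If the $k$-th summand contributes at all, it
contains an eigenvector $\sigma$ with $\ord_x\sigma=mt$, and then \eqref{efil}
gives
$$
0\leq k\leq v(\sigma)+m\vp(v)\leq m\big(tA(v)+\vp(v)\big).
$$
By (V2), it follows that
$\langle\cL_t^n\rangle\cdot\cE\leq nt^{n-1}(tA(v)+\vp(v))$.
\end{proof}

Put $W=\int_0^\ve\delta(t)\,dt\geq0$. Integrating (V1) along the segment $\cL_t$
gives
\begin{equation}\label{evol}
\frac{\vol\cL_\ve}{n+1}=V\sE(\vp)-s\ve^n+W.
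\end{equation}
The divisor $\cE$ has dimension $n\geq2$ and is mapped to a curve in $\cX$. Hence
$\cL^n\cdot\cE=0$, and
\begin{equation}\label{egE}
\gamma\cdot\cE=\delta(\ve)-n\ve^{n-1}s.
\end{equation}

\begin{lemma}\label{lidentity}
We have
$$
\gamma\cdot L+(n+1)W=\ve\,\delta(\ve)+\sum m_F\big(s-\vp(v_F)\big).
$$
\end{lemma}

\begin{proof}
We compute $\gamma\cdot\cL$ in two ways. By (V1) and \eqref{evol},
$$
\gamma\cdot\cL=\cL^{n+1}-\vol\cL_\ve-\ve\langle\cL_\ve^n\rangle\cdot\cE
=s\ve^n-(n+1)W+\ve\,\delta(\ve).
$$
By \eqref{eKY}, $\gamma\cdot\cL=\gamma\cdot L+\sum m_F\vp(v_F)$. Now use
$\sum m_F=\ve^n$.
\end{proof}

\section{The Mabuchi invariant on $\hX$}

\subsection{Statement of the approximation result and outline of proof}

The natural Mabuchi invariant of the big divisor $\cL_\ve$, multiplied by
$V_\ve$, is
$$
\widehat M=\cK_\cY\cdot\langle\cL_\ve^n\rangle+S_\ve\frac{\vol\cL_\ve}{n+1};
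$$
this expression is due to Li \cite{Li2}. It is related to test configurations by
the following result.

\begin{prop}\label{prapprox}
Let $N$ be an ample $\QQ$-divisor on a projective $T$-manifold $Y$ of dimension
$n$, and let $\cY$ be a model of $Y$. Let $\cN=N+G'$, where $G'\geq\cY_0$ is a
$\QQ$-divisor supported on $\cY_0$. Then there are test configurations
$(\cZ_p,\cQ_p)$ of $(Y,N)$ such that:
\begin{enumerate}
\item[(a)] if $\sigma\in H^0(Y,mN)$ and $z^{-k}\sigma$ extends across the central
fibre as a section of $m\cQ_p$, then it also does so as a section of $m\cN$;
\item[(b)] $\cQ_p^{n+1}\to\vol\cN$;
\item[(c)] $\limsup\cK_{\cZ_p}\cdot\cQ_p^n\leq\cK_\cY\cdot\langle\cN^n\rangle$.
\end{enumerate}
\end{prop}

The proof is postponed to \S5. We apply the proposition to $\cN=\cL_\ve$, and
call the resulting potentials $\psi_p$. By (b) and (c),
\begin{equation}\label{elimsup}
\limsup V_\ve\,\sM(\psi_p)\leq\widehat M.
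\end{equation}

It remains to compare $\widehat M$ with $V\sM(\vp)$. We first obtain an exact
formula for the difference. Its two troublesome terms, $\gamma\cdot K_X$ and $W$,
are controlled together by Lemma~\ref{lidentity}. The sum which appears in that
lemma is then absorbed by the lost entropy $\sum m_FA(v_F)$. A last estimate
takes care of the torus.

\subsection{An exact formula}

\begin{lemma}\label{lexact}
Writing $\sJ=\sJ(\vp)$, we have
\begin{align*}
\widehat M-V\sM(\vp)={}&n(n-1)\ve^{n-1}\sJ-(n-1)\delta(\ve)-S_\ve\ve^n\sJ\\
&+S_\ve W-\gamma\cdot K_X-\sum m_FA(v_F).
\end{align*}
\end{lemma}

\begin{proof}
The push-forward of $\cK_\cY$ to $\cX$ is $\cK_\cX$, so
$\cK_\cY\cdot\cL^n=\cK_\cX\cdot\cL^n$. With \eqref{evol} this gives
$$
\widehat M-V\sM(\vp)=-\gamma\cdot\cK_\cY+(S_\ve-S)V(s-\sJ)-S_\ve(s\ve^n-W).
$$
By \eqref{eKY} and \eqref{egE},
$$
\gamma\cdot\cK_\cY=\gamma\cdot K_X+(n-1)\delta(\ve)-n(n-1)\ve^{n-1}s
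+\sum m_FA(v_F),
$$
and by \eqref{eS}, $(S_\ve-S)V=S_\ve\ve^n-n(n-1)\ve^{n-1}$. On substituting, the
terms containing $s$ cancel.
\end{proof}

\subsection{A uniform bound for potentials}

The next lemma is an algebraic counterpart of the exponential integrability of
potentials of finite energy. It is important that $\Lambda$ can be as large as we
please.

\begin{lemma}\label{lskoda}
For every integer $\Lambda\geq1$ there is $C_\Lambda$, depending only on
$\Lambda$ and $(X,L)$, such that
$$
\Lambda\big(s-\vp(v')\big)\leq A(v')+C_\Lambda\sJ(\vp)
\qquad\text{for all }v'\in\Xdiv.
$$
\end{lemma}

\begin{proof}
Put $a=s-\vp(v')$ and $\tau=\min(\ve_1,1/2\Lambda)$. We may assume that
$\Lambda a>A(v')$, so that $v'$ is non-trivial. Pick $y\in c(v')$. If
$\sigma\in\cF^kR_m$ with $k\geq m(s-a/2)$, then $v'(\sigma)\geq ma/2$ by
\eqref{efil}, and so $\ord_y\sigma\geq m\tau$ by \eqref{eizumi}.

The sections vanishing to this order at $y$ have codimension
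$(\tau^n+o(1))m^n/n!$ in $R_m$, because $L_\tau$ is ample on $\hX_y$ with volume
$V-\tau^n$. Asymptotically, therefore, a proportion at least $\tau^n/V$ of the
numbers $k_i/m$ are smaller than $s-a/2$. All of them are at most $s$, and their
mean tends to $\sE(\vp)$. Hence $\sJ(\vp)\geq\tau^na/2V$, and we can take
$C_\Lambda=2\Lambda V\tau^{-n}$.
\end{proof}

\subsection{The contribution of the torus}

This subsection is not needed when $T$ is trivial. Let
$\hR_m=H^0(\hX,mL_\ve)\subset R_m$.

\begin{lemma}\label{ltorus}
There is a constant $B$, depending only on $(X,L,T)$, such that for $\ve\leq1/B$,
$$
\limsup V_\ve\,\sE_{\eta_\ve}(\psi_p)\leq
V\sE_\eta(\vp)+BW+B\ve^n\sJ(\vp)+C|\vp|_T.
$$
\end{lemma}

\begin{proof}
We first bound $\eta_\ve$. As a representation of $T$,
$$
R_m/\hR_m\simeq L_x^{\otimes m}\otimes
\bigoplus_{j<m\ve}\operatorname{Sym}^jT_x^*X,
$$
and there are finitely many possibilities for the representations $L_x$ and
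$T_xX$. The Futaki character is computed from the two leading coefficients of the
dimension and of the total weight, so it changes by $O(\ve^{n-1})$ when $R_m$ is
replaced by $\hR_m$. The mean and covariance of the weights change by $O(\ve^n)$.
Thus $\eta_\ve\to\eta$ as $\ve\to0$, uniformly in $x$. Choose $B$ such that
$|\eta_\ve|\leq B$ on the moment polytope of $(X,L)$ whenever $\ve\leq1/B$.

For a weight $u$, consider the sum of the numbers $k_i-ms$ over the
$u$-eigenspace. We call it $e_m(u)$ for $(R_m,\cF)$, and $\widehat e_m(u)$ for
$\hR_m$ with the induced filtration. We call it $e^p_m(u)$ for $\hR_m$ with the
filtration of $\psi_p$. Then $e_m(u)\leq\widehat e_m(u)$ because $k_i\leq ms$,
and $e_m^p(u)\leq\widehat e_m(u)$ by Proposition~\ref{prapprox}(a). By
\eqref{esections} and \eqref{evol},
$$
\frac{n!}{m^{n+1}}\sum_u(\widehat e_m-e_m)(u)\to W,\qquad
\frac{n!}{m^{n+1}}\sum_u(\widehat e_m-e^p_m)(u)\to
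\frac{\vol\cL_\ve-\cQ_p^{n+1}}{n+1}.
$$
Both sums have non-negative terms. Multiplying these terms by $\eta_\ve(u/m)$ and
using Proposition~\ref{prapprox}(b), we obtain
$$
\limsup V_\ve\,\sE_{\eta_\ve}(\psi_p-s)\leq V\sE_{\eta_\ve}(\vp-s)+BW.
$$
On the left the constant $s$ may be dropped, since $\eta_\ve$ has mean zero for
$\hX$. On the right, write $\eta_\ve=\eta+\ell+\kappa$, where $\ell\in\fa$ and
$\kappa$ is the mean of $\eta_\ve$ for $X$. Then $\ell$ is bounded, and
$V|\kappa|\leq B\ve^n$ because only the weights of $R_m/\hR_m$ contribute to
$\kappa$. The lemma follows from
\[
\sE_{\eta_\ve}(\vp-s)=\sE_\eta(\vp)+\sE_\ell(\vp)-\kappa\sJ(\vp).\qedhere
\]
\end{proof}

\subsection{Summary: the proof of Theorem~\ref{thmain}}

Choose an integer $\Lambda\geq\max(B,1)$ such that $\Lambda L+K_X$ is nef and
$|S_\ve|+B\leq(n+1)\Lambda$ for all $\ve\leq\ve_1$. This choice depends only on
$(X,L,T)$. Using Lemma~\ref{lgamma} and $W\geq0$, then Lemma~\ref{lidentity}, and
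finally Lemma~\ref{lskoda}, we find
\begin{align*}
(S_\ve+B)W-\gamma\cdot K_X&\leq\Lambda\big((n+1)W+\gamma\cdot L\big)\\
&=\Lambda\ve\,\delta(\ve)+\sum m_F\,\Lambda\big(s-\vp(v_F)\big)\\
&\leq\Lambda\ve\,\delta(\ve)+\sum m_FA(v_F)+C_\Lambda\ve^n\sJ.
\end{align*}
Combine this with \eqref{elimsup} and Lemmas~\ref{lexact} and~\ref{ltorus}. The
sums $\sum m_FA(v_F)$ cancel, and we are left with
\begin{align*}
\limsup V_\ve\,\sM_T(\psi_p)\leq{}&V\sM_T(\vp)+n(n-1)\ve^{n-1}\sJ\\
&-(n-1-\Lambda\ve)\,\delta(\ve)+C\ve^n\sJ+C|\vp|_T.
\end{align*}
For $\ve\leq1/2\Lambda$ the factor $n-1-\Lambda\ve$ is positive. By
Lemma~\ref{ldelta},
$$
\delta(\ve)\geq n\ve^{n-1}\big(\sJ-w_\ve(\vp,v)\big).
$$
So the second and third terms on the right add up to at most
$\alpha_\ve w_\ve(\vp,v)+n\Lambda\ve^n\sJ$. This proves \eqref{emain}.\qed

\section{Approximation of big divisors by test configurations}

It remains to prove Proposition~\ref{prapprox}. A statement of this kind was
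conjectured by Li \cite{Li2} and proved by Trusiani \cite{T1}, and we claim no
priority for it. We give a proof because we need equivariance and property (a).
The use of adjoint divisors to improve a test configuration goes back to Li and
Xu \cite{LX}.

Write $f=\vol^{1/(n+1)}$. All base ideals below are invariant under the connected
group $T\times\CC^*$ and cosupported on the central fibre, so they can be
principalized on models.

\subsection{The construction}

Let $p$ be a large integer, and put $N_p=N-K_Y/p$ and $\cN_p=N_p+G'$. There is a
positive integer $c$, independent of $p$, such that $N_p$ and $cN_p+K_Y$ are
ample. In particular $\cN_p$ is big.

For $k$ divisible, principalize the base ideal of $|k\cN_p|$ on a model $\cY'$,
and let $k\cB$ be the moving part. Then $\cB$ is semiample. Since $|kN_p|$ has no
base points, $\cB=N_p+G''$ with $0\leq G''\leq G'$. By Fujita's theorem
\cite[11.4.7]{Laz} we can choose $k$ so that
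\begin{equation}\label{efujita}
f(\cB)\geq f(\cN_p)-p^{-2}.
\end{equation}

By \eqref{eK} applied to $Y$, the divisors $\Delta=\cK_\cY-K_Y$ and
$\Delta'=\cK_{\cY'}-K_Y$ are effective and supported on the central fibres. Put
$$
\cD=\cB+\cK_{\cY'}/p=N+G''+\Delta'/p.
$$
For small rational $\theta>0$,
$$
p\cD\sim_\QQ K_{\cY'}+(\cY'_{0,\mathrm{red}}-\theta\cY'_0)
+\big(p\cB+(1+\theta)\cY'_\infty\big).
$$
The last bracket is semiample, so by Bertini's theorem $p\cD$ is $\QQ$-linearly
equivalent to the log canonical divisor of a klt pair. Its section ring is
therefore finitely generated \cite[Corollary~1.1.2]{BCHM}. Principalizing the
base ideal of a sufficiently divisible multiple, we obtain a model $\cZ$ on which
$$
\cD=\cQ+\Gamma,\qquad\vol\cQ=\vol\cD,
$$
where $\cQ$ is semiample and $\Gamma$ is effective and supported on $\cZ_0$. Thus
$(\cZ,\cQ)$ is a test configuration of $(Y,N)$.

\subsection{The estimates}

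The divisor
$$
\cD-(1-c/p)\cB=(cN_p+K_Y+cG''+\Delta')/p
$$
is pseudo-effective, and the push-forward of $\cD$ to $\cY$ is at most
$\cN+\Delta/p$. Hence
\begin{equation}\label{esandwich}
(1-c/p)f(\cB)\leq f(\cQ)\leq f(\cN+\Delta/p).
\end{equation}
Together with \eqref{efujita}, this shows that $\cQ$ is big and that
$f(\cQ)\to f(\cN)$ as $p\to\infty$.

The pair $(\cY',\cY'_{0,\mathrm{red}})$ is log canonical, so
$\Gamma'=\cK_\cZ-\cK_{\cY'}$ is effective and exceptional over $\cY'$. Adding
$\Gamma'/p$ to $\cD$ does not change the volume. It follows that
$\vol(\cQ+t(\Gamma+\Gamma'/p))$ is constant for $0\leq t\leq1$, and (V1) gives
$\cQ^n\cdot(\Gamma+\Gamma'/p)=0$. Now
$$
\cK_\cZ/p=\cQ-\cB+\Gamma+\Gamma'/p,
$$
and $\cB\cdot\cQ^n\geq f(\cB)f(\cQ)^n$ by the Khovanskii--Teissier inequality.
Using \eqref{efujita} and \eqref{esandwich} we conclude that
\begin{align*}
\cK_\cZ\cdot\cQ^n&=p\,(\cQ-\cB)\cdot\cQ^n\leq
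p\,f(\cQ)^n\big(f(\cQ)-f(\cB)\big)\\
&\leq f(\cQ)^n\Big(p\big[f(\cN+\Delta/p)-f(\cN-K_Y/p)\big]+1/p\Big).
\end{align*}
Since $\Delta+K_Y=\cK_\cY$, the last expression tends to
$\cK_\cY\cdot\langle\cN^n\rangle$ by (V1). So (b) and (c) hold for $(\cZ,\cQ)$.

Finally, fix an integer $c'$ with $\Delta\leq c'\cY_0$, and set $\cZ_p=\cZ$ and
$\cQ_p=\cQ-(c'/p)\cZ_0$. This changes the intersection numbers in (b) and (c) by
$O(1/p)$. The push-forward of $\cQ_p$ to $\cY$ is at most $\cN$, which gives (a)
and completes the proof.\qed

\end{document}
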